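\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{\mathsf d}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[A short proof of the L\'evy-Gromov-Milman inequality]
{A short proof of the sharp isoperimetric inequalities in metric-measure spaces with lower Ricci curvature bounds}
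\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Cavalletti and Mondino that the sharp isoperimetric inequalities of L\'evy-Gromov and E.~Milman hold in $\RCD^*(K,N)$ spaces. The space is not decomposed into needles. We minimize the measure of a collar of fixed width, which takes only Hausdorff compactness, and we carry the first variation inequality from one level of the distance function to the next by Hall's marriage theorem. Curvature enters only through the definition of $\CD^*(K,N)$, so the inequalities are obtained in every $\CD^*(K,N)$ space, with no non-branching assumption. The rigidity of the ambient space in the case of equality follows from the same estimate.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Isoperimetry}

Let $(X,\sfd,\mm)$ be a metric measure space, that is, a complete separable metric space with a Borel probability measure. For $E\subset X$ put $\sfd_E:=\sfd(\cdot,E)$ and $E^\ve:=\{\sfd_E<\ve\}$. The Minkowski content of a Borel set $E$ and the isoperimetric profile of $X$ are
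$$
\mm^+(E):=\liminf_{\ve\downarrow0}\frac{\mm(E^\ve)-\mm(E)}{\ve},
\qquad
\cI_{(X,\sfd,\mm)}(v):=\inf\{\mm^+(E):\mm(E)=v\}.
$$
Gromov \cite[Appendix C]{Gro} proved that, among $N$-dimensional Riemannian manifolds with Ricci curvature at least $K>0$ and normalized volume, the round sphere has the smallest profile. E.~Milman \cite{Mil} found the sharp lower bound $\cI_{K,N,D}$ for weighted manifolds with curvature at least $K\in\R$, dimension at most $N$ and diameter at most $D$. Both proofs take an optimal set, show that its boundary has constant mean curvature, and apply the Heintze-Karcher inequality \cite{HK} on its two sides. They depend on the regularity theory for perimeter minimizers.

\subsection{Ricci curvature lower bounds for metric measure spaces}

The curvature-dimension condition $\CD(K,N)$ of Lott-Villani \cite{LV} and Sturm \cite{StI,StII} expresses a lower Ricci bound through optimal transport. Bacher and Sturm \cite{BS} introduced the weaker condition $\CD^*(K,N)$. An $\RCD^*(K,N)$ space is a $\CD^*(K,N)$ space whose Sobolev space $W^{1,2}$ is Hilbert \cite{AGS,EKS}.

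Cavalletti and Mondino \cite{CM} extended the inequalities of Gromov and Milman to $\RCD^*(K,N)$ spaces, and more generally to essentially non-branching $\CD^*(K,N)$ spaces. Their proof adapts Klartag's needle decomposition \cite{Kla} and builds on \cite{BC,Cav,CM3,RS}. One shows that the rays of an $L^1$ transport problem branch only on a null set, constructs a measurable quotient map, and disintegrates $\mm$ along the rays. One then proves that the conditional measures have continuous densities and, using uniqueness of optimal plans, that they inherit the curvature bound. Finally the densities are smoothed so that Milman's theorem applies.

The other approaches known to us cover only part of this result. Petrunin \cite{Pet} sketched a proof for Alexandrov spaces of curvature at least $1$. For $\RCD$ spaces whose measure is a multiple of $\mathcal H^N$, Antonelli, Pasqualetto, Pozzetta and Semola \cite{APPS} obtained mean curvature bounds for isoperimetric sets from the theory of sets of finite perimeter, and the L\'evy-Gromov inequality follows \cite[Theorem 4.13]{Poz}. The heat flow gives the Gaussian inequality in $\RCD(K,\infty)$ spaces \cite{AM}. Ketterer's Heintze-Karcher inequality for metric measure spaces \cite{KetHK} is itself derived from the needle decomposition.

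\subsection{Main results}

We prove the following two statements directly from the definition of $\CD^*(K,N)$.

\begin{theorem}[L\'evy-Gromov in $\CD^*(K,N)$ spaces]\label{T:LG}
Let $(X,\sfd,\mm)$ satisfy $\CD^*(K,N)$ with $K>0$ and $N\ge2$ an integer. Let $\mathbb S$ be the round $N$-sphere of Ricci curvature $K$. If $E\subset X$ is Borel and $C\subset\mathbb S$ is a cap with $|C|/|\mathbb S|=\mm(E)$, then $\mm^+(E)\ge|\partial C|/|\mathbb S|$.
\end{theorem}

This is a case of the next theorem. The function $\cI_{K,N,D}$ is recalled in Section~\ref{SS:model}.

\begin{theorem}[L\'evy-Gromov-Milman in $\CD^*(K,N)$ spaces]\label{T:main}
Let $(X,\sfd,\mm)$, with $\mm(X)=1$, have diameter at most $D\in(0,\infty]$ and satisfy $\CD^*(K,N)$, where either $K\in\R$ and $N\in(1,\infty)$, or $K\ge0$ and $N=1$. Then
$$
\mm^+(E)\ge\cI_{K,N,D}(\mm(E))\qquad\text{for every Borel set }E\subset X.
$$
\end{theorem}

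\begin{remark}
Theorem \ref{T:main} contains the main theorem of Cavalletti and Mondino \cite[Theorem 1.2]{CM}. It also contains their version for essentially non-branching $\CD_{loc}(K,N)$ spaces. Indeed these spaces satisfy $\CD^*(K,N)$, where one may take $K=0$ if $N=1$, by the local-to-global theorem of \cite{BS,CM3}; the same reduction is made in \cite{CM}. To our knowledge the inequality was not known for general branching spaces, such as those in \cite{Mag}.
\end{remark}

The same argument shows what (almost) equality implies for the ambient space, as in \cite[Theorems 1.4 and 1.5]{CM}. We do not revisit the description of the extremal sets given there.

\begin{corollary}\label{C:rigid}
For $N>1$, $v\in(0,1)$ and $\ve>0$ there is $\delta>0$ such that every $\CD^*(N-1-\delta,N+\delta)$ space with $\cI_{(X,\sfd,\mm)}(v)\le\cI_{N-1,N,\infty}(v)+\delta$ has diameter at least $\pi-\ve$. In particular, an $\RCD^*(N-1,N)$ space with $N\ge2$ and $\cI_{(X,\sfd,\mm)}(v)=\cI_{N-1,N,\infty}(v)$ is a spherical suspension.
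\end{corollary}

\subsection{Outline of the argument}

We return to the scheme of Gromov and Milman, but work at a positive scale $r$, where no regularity is needed. In place of the perimeter we minimize the measure of the collar between two compact sets $A,B$ at distance at least $r$, with a penalty on $\mm(A)$.

Let $Z$ be a compact set containing every shortest path from its points to $A$, and let $h_Z(t)$ be the area of its section $Z\cap\{\sfd_A=t\}$. Sliding the collar along $Z$ gives
$$
h_Z(r)\le\lambda\,h_Z(0),
$$
with the same $\lambda$ for all $Z$ (Section \ref{S:pairs}). This plays the role of constant mean curvature.

To propagate this inequality we do not follow single geodesics. We consider instead the worst ratio $\cM(s,t)=\inf_Z h_Z(s)/h_Z(t)$. By the marriage theorem, mass near level $t$ can be sent back to level $s$ with a density bound governed by $\cM(s,t)$. The curvature condition, applied to this transport, gives a midpoint concavity inequality for $\cM(\cdot,t)^{1/(N-1)}$. Iterating it over the levels $0,r,2r,\dots$ yields a Heintze-Karcher inequality (Sections \ref{S:lower} and \ref{S:HK}). In Section \ref{S:iso} we apply it to $A$ and to $B$ and let $r\to0$.

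Several ingredients are borrowed, although we prove each in the form needed. The quantity $\cM$ is an analogue of Pl\"unnecke's magnification ratio in additive combinatorics \cite{Plu,Ptd}, which suggested the argument. That a transport along rays which preserves the order of the levels is $W_2$-optimal is an observation of Cavalletti \cite{Cav}. The passage from $N$ to $N-1$ by optimizing the widths of two slabs comes from \cite{CS} and \cite[Section 4]{CM}. Lemma \ref{L:mono} is a version of a property of parallel sets due to Kneser and Stach\'o \cite{Kne,Sta}. Collar functionals in $\R^n$ are studied in \cite{CN}, and the final comparison with the model follows \cite{Mil}.

\section{Prerequisites}

We assume $\supp\mm=X$. This loses nothing, since passing to the support preserves the curvature condition and increases neither the diameter nor the Minkowski content. We write $\cP(X)$ for the Borel probability measures and $W_2$ for the quadratic Wasserstein distance. Optimal couplings always refer to the cost $\sfd^2$.

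\subsection{Geometry of metric measure spaces}

Let $s_\kappa,c_\kappa$ be the solutions of $f''+\kappa f=0$ with $s_\kappa(0)=c_\kappa'(0)=0$ and $s_\kappa'(0)=c_\kappa(0)=1$. For $\theta\in(0,1)$ set
$$
\sigma^{(\theta)}_{K,N}(t):=\frac{s_{K/N}(\theta t)}{s_{K/N}(t)}\qquad\text{if }t>0\text{ and }Kt^2<N\pi^2,
$$
with value $\theta$ at $t=0$ and value $+\infty$ if $Kt^2\ge N\pi^2$.

\begin{definition}[\cite{BS}]
The space satisfies $\CD^*(K,N)$ if, for all probability measures $\mu_0=\rho_0\mm$ and $\mu_1=\rho_1\mm$ with bounded support, there are an optimal coupling $q$ and a $W_2$-geodesic $\mu_\theta=\rho_\theta\mm$ between them such that
\begin{equation}\label{E:CD}
\int\rho_\theta^{1-\frac1{N'}}d\mm\ge\int\Big[\sigma^{(1-\theta)}_{K,N'}(\sfd(x,y))\,\rho_0(x)^{-\frac1{N'}}+\sigma^{(\theta)}_{K,N'}(\sfd(x,y))\,\rho_1(y)^{-\frac1{N'}}\Big]dq
\end{equation}
for all $\theta\in(0,1)$ and $N'\ge N$.
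\end{definition}

Such a space is proper and geodesic, and it is bounded if $K>0$ \cite{BS,StI}. Theorem \ref{T:main} is trivial when $K\le0$ and $D=\infty$, because the model profile then vanishes. \emph{So from now on $X$ is a compact geodesic $\CD^*(K,N)$ space.} We take $N>1$; the case $N=1$ is deduced at the end. We abbreviate $\sigma^{(\theta)}:=\sigma^{(\theta)}_{K,N}$.

Call $\mu_\theta$ a \emph{$\theta$-intermediate point} of $\mu_0,\mu_1\in\cP(X)$ if its $W_2$-distances from them are $\theta W_2(\mu_0,\mu_1)$ and $(1-\theta)W_2(\mu_0,\mu_1)$. By the gluing lemma, $\mu_\theta$ is then the law of $z$ for a random triple $(x,z,y)$ such that $(x,y)$ is an optimal coupling of $\mu_0,\mu_1$ and, almost surely, $\sfd(x,z)=\theta\sfd(x,y)$ and $\sfd(z,y)=(1-\theta)\sfd(x,y)$ \cite[Lemma 2.11]{StI}.

\begin{lemma}\label{L:BM}
Let $\theta\in(0,1)$ and let $\mu_0,\mu_1\in\cP(X)$ satisfy $M_i\mu_i\le\mm$, where $M_0\ge0$ and $M_1>0$. Then there are an optimal coupling $q$ and a $\theta$-intermediate point $\mu_\theta$ such that, with $0\cdot\infty=0$,
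$$
\mm(\supp\mu_\theta)^{1/N}\ge\int\Big[\sigma^{(1-\theta)}(\sfd(x,y))\,M_0^{1/N}+\sigma^{(\theta)}(\sfd(x,y))\,M_1^{1/N}\Big]dq .
$$
\end{lemma}

\begin{proof}
Put $U(\mu):=\int\rho^{1-1/N}d\mm$, where $\rho$ is the density of the absolutely continuous part of $\mu$. H\"older's inequality gives $U(\mu)\le\mm(\supp\mu)^{1/N}$, so for $M_0>0$ the claim follows from \eqref{E:CD}. For $M_0=0$, approximate $\mu_0$ weakly by absolutely continuous measures, drop the first term on the right of \eqref{E:CD}, and take weak limits of the couplings and of the intermediate points. The inequality passes to the limit, because $U$ is upper semicontinuous \cite[Lemma 1.1]{StII} and $\sigma^{(\theta)}$ is continuous with values in $[0,\infty]$.
\end{proof}

\subsection{The marriage theorem for measures}

For $R\subset X\times X$ and $S\subset X$ write $R(S):=\{x:(x,y)\in R\text{ for some }y\in S\}$.

\begin{theorem}[Hall, Strassen]\label{T:Hall}
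Let $R\subset X\times X$ be closed, $\mu_1\in\cP(X)$ and $M\ge0$. Suppose that $R(S)\ne\emptyset$ and $\mm(R(S))\ge M\mu_1(S)$ for every nonempty compact $S\subset\supp\mu_1$. Then there is a probability measure on $R$ whose second marginal is $\mu_1$ and whose first marginal $\mu_0$ satisfies $M\mu_0\le\mm$.
\end{theorem}

Necessarily $M\le1$. The case $M=1$ is \cite[Theorem 11]{Str}. The case $0<M<1$ reduces to it by adding to the second factor an isolated point, related to all of $X$, which carries the mass $1-M$ missing from $M\mu_1$. For $M=0$ the claim is obvious when $\mu_1$ has finite support, and follows in general by taking a weak limit.

\subsection{The model isoperimetric profile}\label{SS:model}

Given $H\in\R$, let $\kappa:=K/(N-1)$ and $j:=c_\kappa+\frac H{N-1}s_\kappa$. Define $J_{H,K,N}:=j^{N-1}$ on the largest interval containing $0$ on which $j>0$, and $J_{H,K,N}:=0$ elsewhere. We write $J_H$ when $K,N$ are understood.

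The zeros of $j$ are simple, so $J_{H,K,N}(t)$ is jointly continuous in all its arguments. Clearly $J_H(0)=1$ and $J_H(-t)=J_{-H}(t)$. For $t>0$, the function $H\mapsto J_H(t)$ is nondecreasing, is strictly increasing where it is positive, and tends to $0$ as $H\to-\infty$.

For an interval $L$ let $\mu_{H,L}$ be the probability measure on $L$ with density proportional to $J_H$. For $D<\infty$, Milman's profile \cite{Mil} is
\begin{equation}\label{E:model}
\cI_{K,N,D}(v):=\inf_{H\in\R,\ a\in[0,D]}\cI_{(\R,|\cdot|,\mu_{H,[-a,D-a]})}(v).
\end{equation}
For $D=\infty$ one replaces $[-a,D-a]$ by $\R$ if $K>0$, and sets $\cI_{K,N,\infty}:=0$ if $K\le0$. For $N=1$ the model densities are constant and $\cI_{K,1,D}=1/D$ on $(0,1)$; see \cite[Section 6.1]{CM}. All these profiles vanish at $v=0,1$.

\section{Lower sets of a distance function}\label{S:lower}

Fix a nonempty compact set $A\subset X$ and put $u:=\sfd_A$. Write
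$$
x\preceq y\quad\Longleftrightarrow\quad u(y)-u(x)=\sfd(x,y).
$$
This is a closed partial order. If $x\preceq y$, then every geodesic from $x$ to $y$ is increasing for $\preceq$. Following a geodesic from $y$ to a nearest point of $A$, we find for each $s\in[0,u(y)]$ a point $x\preceq y$ with $u(x)=s$.

The \emph{shadow} of a compact set $S$ is the compact set $S^\downarrow:=\{x:x\preceq y\text{ for some }y\in S\}$. A \emph{lower set} for $u$ is a compact set $Z$ with $Z^\downarrow=Z$. Every shadow is a lower set.

The next lemma is our only use of optimal transport.

\begin{lemma}\label{L:transport}
Let $S$ be compact with $\mm(S)>0$, and let $\alpha:\R\to\R$ be affine with slope $\ell>0$ and $0\le\alpha(t)\le t$ for $t\in u(S)$. For $\theta\in(0,1)$ put
\begin{align*}
R&:=\{(x,y)\in X\times S:\ x\preceq y,\ u(x)=\alpha(u(y))\},\\
S_\theta&:=\{z:\ z\preceq y\text{ and }u(z)=(1-\theta)\alpha(u(y))+\theta u(y)\text{ for some }y\in S\}.
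\end{align*}
If $M\ge0$ and $\mm(R(S'))\ge M\mm(S')$ for all compact $S'\subset S$, then
$$
\mm(S_\theta)\ge\mm(S)\inf_{t\in u(S)}\Big[\sigma^{(1-\theta)}(t-\alpha(t))\,M^{1/N}+\sigma^{(\theta)}(t-\alpha(t))\Big]^N .
$$
\end{lemma}

\begin{proof}
Let $\mu_1:=\mm|_S/\mm(S)$. Theorem \ref{T:Hall} gives a measure $\mu_0$ with $M\mm(S)\mu_0\le\mm$ and a coupling of $\mu_0,\mu_1$ concentrated on $R$. Consider
$$
c(x,y):=\ell\big[\sfd(x,y)^2-(u(y)-u(x))^2\big]+\big[u(x)-\alpha(u(y))\big]^2 .
$$
This function is nonnegative, and its zero set in $X\times S$ is $R$. The terms in $u(x)u(y)$ cancel, so $c-\ell\sfd^2$ is a function of $x$ plus a function of $y$. Thus $c$ and $\sfd^2$ have the same minimizing couplings. One coupling has $c$-cost zero, so \emph{every} optimal coupling of $\mu_0,\mu_1$ is concentrated on $R$.

It follows that every $\theta$-intermediate point is supported in the compact set $S_\theta$. On $R$ we have $\sfd(x,y)=u(y)-\alpha(u(y))$. Now apply Lemma \ref{L:BM} with $M_0=M\mm(S)$ and $M_1=\mm(S)$.
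\end{proof}

For a lower set $Z$ and $t\ge0$, define the area of the section of $Z$ at level $t$ by
$$
h_Z(t):=\liminf_{\ve\downarrow0}\frac{\mm(Z\cap\{t<u<t+\ve\})}{\ve}.
$$
For $t>0$ let $Z^{(t)}:=(Z\cap\{u\ge t\})^\downarrow$ be the part of $Z$ which reaches level $t$. It is contained in $Z$ and agrees with $Z$ on $\{u\ge t\}$. Hence
\begin{equation}\label{E:trim}
h_{Z^{(t)}}\le h_Z,\qquad\text{with equality on }[t,\infty).
\end{equation}
We shall also look at $Z^{(t)}$ from its other end. If it is nonempty, so is $T:=Z\cap\{u=t\}$, and we put
\begin{equation}\label{E:Y}
Y_\eta:=\{u+\sfd_T\le t+\eta\},\qquad\eta\ge0.
\end{equation}
Each $Y_\eta$ is a lower set \emph{for $\sfd_T$}: along a shortest path to $T$ the function $\sfd_T$ decreases at unit speed, while $u$ is $1$-Lipschitz. As $\eta\downarrow0$ these sets decrease to $Y_0$. Since $u+\sfd_T\ge t$ everywhere,
\begin{equation}\label{E:Y0}
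Y_0=T^\downarrow=Z^{(t)}\cap\{u\le t\},\qquad\text{and}\qquad\sfd_T=t-u\ \text{ on }Y_0 .
\end{equation}

The case $M=0$ of Lemma \ref{L:transport} gives all the regularity we need. Set
$$
w(t):=t^Ne^{\beta t},\qquad\beta:=\sqrt{N|K|}.
$$
Then $\sigma^{(s/t)}(t)^N\ge w(s)/w(t)$ for $0<s<t$. For $K\ge0$ this follows from $\sigma^{(\theta)}\ge\theta$, and for $K<0$ from the fact that $\sinh(x)/(xe^x)$ is decreasing.

\begin{lemma}\label{L:mono}
Let $Z$ be a lower set.
\begin{enumerate}
\item On $(0,\infty)$, the function $h_Z$ is finite, right continuous, and a density of $u_\sharp(\mm|_Z)$. Moreover $h_Z/w$ is nonincreasing there.
\item For $t>0$, the function $s\mapsto h_{Z^{(t)}}(s)/w(t-s)$ is finite and nondecreasing on $[0,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\nu:=u_\sharp(\mm|_Z)$, $0<s<t$ and $\ve>0$. Apply Lemma \ref{L:transport} with $S=Z\cap\{t\le u\le t+\ve\}$, $\alpha(\tau)=\tau-t$, $M=0$ and $\theta=s/t$. Since $S_\theta\subset Z\cap\{s\le u\le s+\ve\}$, we get
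$$
\nu([s,s+\ve])\ge\frac{w(s)}{w(t)}\,\nu([t,t+\ve]),
$$
which is trivial if $\mm(S)=0$. So $t\mapsto\nu([t,t+\ve])/(\ve w(t))$ is nonincreasing. As $\ve\downarrow0$ these functions converge to $\nu/w$ as distributions on $(0,\infty)$. Hence $\nu/w$ has nonpositive derivative and is a nonincreasing function. Its right continuous representative is $h_Z/w$.

(2) We may assume $Z^{(t)}\ne\emptyset$. By (1), applied to $\sfd_T$ and $Y_0$, the measure $(\sfd_T)_\sharp(\mm|_{Y_0})$ has a finite density $g$ on $(0,\infty)$ with $g/w$ nonincreasing. By \eqref{E:Y0}, for $s\in[0,t)$ the number $h_{Z^{(t)}}(s)$ is the left limit of $g$ at $t-s$.
\end{proof}

\section{Magnification ratios and a Heintze-Karcher inequality}\label{S:HK}

For $0\le s<t$ with $h_X(t)>0$, define the \emph{magnification ratio}
$$
\cM(s,t):=\inf\Big\{\frac{h_Z(s)}{h_Z(t)}:\ Z\text{ a lower set with }h_Z(t)>0\Big\}.
$$
It is finite, as one sees by taking $Z=X^{(t)}$. It also controls nearby levels, uniformly in $Z$: for every lower set $Z$,
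\begin{equation}\label{E:near}
h_Z(s')\ge\frac{w(t-s')}{w(t-s)}\,\frac{w(t)}{w(t')}\,\cM(s,t)\,h_Z(t')\qquad\text{if }s\le s'<t\le t'.
\end{equation}
Indeed, by \eqref{E:trim} we may replace $Z$ by $Z^{(t)}$. We then pass from $s'$ to $s$ by Lemma \ref{L:mono}(2), from $s$ to $t$ by the definition of $\cM$, and from $t$ to $t'$ by Lemma \ref{L:mono}(1).

\begin{proposition}\label{P:mid}
Let $r>0$ with $|K|r^2\le1$, let $s\ge0$ and $t=s+2r$, and assume $h_X(t)>0$. Then
$$
\cM(s,t)^{\frac1{N-1}}+1\le2\,c_{K/N}(r)^{\frac N{N-1}}\,\cM(s+r,t)^{\frac1{N-1}} .
$$
\end{proposition}

\begin{proof}
Fix a lower set $Z$ with $h_Z(t)>0$, a slope $\ell>0$ and $\delta\in(0,2r/\ell)$. We apply Lemma \ref{L:transport} with
$$
S:=Z\cap\{t\le u\le t+\delta\},\qquad\alpha(\tau):=s+\ell(\tau-t),\qquad\theta:=1/2 .
$$
By \eqref{E:near} there are constants $M_\delta\ge0$, tending to $\cM(s,t)$ as $\delta\downarrow0$, such that $h_{Z'}(\alpha(\tau))\ge M_\delta h_{Z'}(\tau)$ for all lower sets $Z'$ and all $\tau\in[t,t+\delta]$.

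\medskip
\textbf{Step 1.} We check the hypothesis of Lemma \ref{L:transport} with $M=\ell M_\delta$. Let $S'\subset S$ be compact. Divide $[t,t+\delta]$ into $n$ equal closed intervals $I_i$, with interiors $I_i^\circ$, and put
$$
Z_i:=(S'\cap\{u\in I_i\})^\downarrow,\qquad W_i:=Z_i\cap\{u\in\alpha(I_i^\circ)\}.
$$
By Lemma \ref{L:mono}(1),
$$
\mm(W_i)=\ell\int_{I_i}h_{Z_i}(\alpha(\tau))\,d\tau\ge\ell M_\delta\int_{I_i}h_{Z_i}(\tau)\,d\tau\ge\ell M_\delta\,\mm(S'\cap\{u\in I_i\}).
$$
The sets $W_i$ are disjoint and lie in
$$
\{x:\ x\preceq y\text{ and }|u(x)-\alpha(u(y))|\le\ell\delta/n\text{ for some }y\in S'\}.
$$
This set therefore has measure at least $\ell M_\delta\mm(S')$. By compactness of $S'$ it decreases to $R(S')$ as $n\to\infty$. Hence $\mm(R(S'))\ge\ell M_\delta\mm(S')$.

\medskip
\textbf{Step 2.} We have $S_{1/2}\subset Z\cap\{s+r\le u\le s+r+\frac{1+\ell}2\delta\}$ and $\sigma^{(1/2)}(2r)=1/(2c_{K/N}(r))$. Divide the conclusion of Lemma \ref{L:transport} by $\delta$ and let $\delta\downarrow0$:
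$$
\frac{1+\ell}2\,h_Z(s+r)\ge\Big[\frac{(\ell\cM(s,t))^{1/N}+1}{2c_{K/N}(r)}\Big]^Nh_Z(t).
$$
By continuity this also holds for $\ell=0$. Choose $\ell=\cM(s,t)^{1/(N-1)}$, so that $(\ell\cM(s,t))^{1/N}=\ell$. Then
$$
\frac{h_Z(s+r)}{h_Z(t)}\ge c_{K/N}(r)^{-N}\Big(\frac{1+\ell}2\Big)^{N-1},
$$
and we take the infimum over $Z$.
\end{proof}

\begin{definition}
Let $r,\lambda>0$. A nonempty compact set $A$ has \emph{growth at most $\lambda$ at scale $r$} if $h_Z(r)\le\lambda h_Z(0)$ for every lower set $Z$ for $\sfd_A$.
\end{definition}

Growth at most $1+Hr$ is our substitute for mean curvature at most $H$.

\begin{theorem}[Heintze-Karcher inequality]\label{T:HK}
Let $r_n\downarrow0$ and $H\in\R$, and let $A_n$ have growth at most $\lambda_n=1+Hr_n+o(r_n)$ at scale $r_n$. Assume that $\max\sfd_{A_n}\to b$ and that $\mm(\{0<\sfd_{A_n}<r_n\})\le(p+o(1))r_n$ for some $p\in[0,\infty)$. Then
$$
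\limsup_{n\to\infty}\mm(\{\sfd_{A_n}\ge r_n\})\le p\int_0^bJ_{H,K,N}(t)\,dt .
$$
\end{theorem}

\begin{proof}
Take $n$ large and write $r=r_n$, $u=\sfd_{A_n}$. Define $\kappa=K_n/(N-1)<\pi^2/(4r^2)$ and $H_n$ by
$$
c_\kappa(r)=c_{K/N}(r)^{\frac N{N-1}},\qquad c_\kappa(r)+\frac{H_n}{N-1}s_\kappa(r)=\lambda_n^{\frac1{N-1}} .
$$
Taylor expansion gives $K_n\to K$ and $H_n\to H$. The numbers $j_i:=c_\kappa(ir)+\frac{H_n}{N-1}s_\kappa(ir)$ satisfy
$$
j_0=1,\qquad j_1^{N-1}=\lambda_n,\qquad j_{i+1}+j_{i-1}=2c_\kappa(r)j_i .
$$

\medskip
\textbf{Step 1.} Let $k\ge1$ be such that $h_X(kr)>0$. Then $h_X>0$ on $(0,kr]$ by Lemma \ref{L:mono}(1). We claim that for $1\le i\le k$
\begin{equation}\label{E:ind}
j_i>0\quad\text{and}\quad h_Z(ir)\le\Big(\frac{j_i}{j_{i-1}}\Big)^{N-1}h_Z((i-1)r)\quad\text{for all lower sets }Z.
\end{equation}
For $i=1$ this is the hypothesis. Suppose it holds up to some $i<k$, and put
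$$
x:=\cM((i-1)r,(i+1)r)^{\frac1{N-1}},\qquad y:=\cM(ir,(i+1)r)^{\frac1{N-1}} .
$$
Then \eqref{E:ind} gives $x\ge y\,j_{i-1}/j_i$, and Proposition \ref{P:mid} gives
$$
1\le2c_\kappa(r)y-x\le\Big(2c_\kappa(r)-\frac{j_{i-1}}{j_i}\Big)y=\frac{j_{i+1}}{j_i}\,y .
$$
This is \eqref{E:ind} for $i+1$.

The zeros of $c_\kappa+\frac{H_n}{N-1}s_\kappa$ are simple and more than $r$ apart. As this function is positive at $0,r,\dots,kr$, it is positive on $[0,kr]$, and so $j_k^{N-1}=J_{H_n,K_n,N}(kr)$. Chaining the inequalities \eqref{E:ind} we obtain
\begin{equation}\label{E:MJ}
\cM(0,kr)\,J_{H_n,K_n,N}(kr)\ge1 .
\end{equation}

\medskip
\textbf{Step 2.} Use \eqref{E:near} with $Z=X$, $s=0$ and $t=kr$. Together with \eqref{E:MJ} it gives
$$
w(kr-s')\,h_X(t')\le J_{H_n,K_n,N}(kr)\,w(t')\,h_X(s')\qquad\text{for }0<s'<r,\ t'\ge kr .
$$
This is also true when $h_X(kr)=0$, since then $h_X(t')=0$. Integrating over $s'\in(0,r)$ and $t'\in[kr,(k+1)r)$, we get for every $k\ge1$
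$$
\mm(\{kr\le u<(k+1)r\})\le e^{2\beta r}\,\omega_k\,J_{H_n,K_n,N}(kr)\,\mm(\{0<u<r\}),
$$
where $\omega_k:=\int_k^{k+1}t^Ndt\big/\int_{k-1}^kt^Ndt$. Summing over $k$,
$$
\mm(\{u\ge r\})\le(p+o(1))\sum_{1\le k\le(\max u)/r}\omega_k\,r\,J_{H_n,K_n,N}(kr).
$$
Since $\omega_k\to1$ as $k\to\infty$, and $J_{H_n,K_n,N}\to J_{H,K,N}$ locally uniformly, the sum tends to $\int_0^bJ_{H,K,N}$.
\end{proof}

\section{Optimal collars}\label{S:pairs}

Fix $v\in(0,1)$ and $\Lambda,r>0$ with $2\Lambda r<1$. A pair $(A,B)$ of compact, possibly empty, subsets of $X$ is \emph{admissible} if $\sfd(x,y)\ge r$ for all $x\in A$ and $y\in B$. For such pairs set
$$
F(A,B):=\frac{1-\mm(A)-\mm(B)}r+\Lambda\,(\mm(A)-v)^2 .
$$
Both terms are nonnegative. The condition $2\Lambda r<1$ makes $F$ a decreasing function of each of $\mm(A)$ and $\mm(B)$.

\begin{theorem}\label{T:pair}
Assume $\inf F<\Lambda\min\{v,1-v\}^2$. Then $F$ has a minimizer $(A,B)$, with $A$ and $B$ nonempty, such that:
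\begin{enumerate}
\item $B=\{\sfd_A\ge r\}$ and $A=\{\sfd_B\ge r\}$;
\item $\max\sfd_A+\max\sfd_B\le\diam X+r$;
\item at scale $r$, the set $A$ has growth at most $\lambda$ and the set $B$ has growth at most $1/\lambda$, where $\lambda:=1+2\Lambda r(v-\mm(A))>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Step 1.} The admissible pairs form a compact set for Hausdorff convergence, and $\mm$ is upper semicontinuous for this convergence. So a minimizer exists. Neither set is empty, because $F(\emptyset,B)\ge\Lambda v^2$ and $F(A,\emptyset)\ge\Lambda(1-v)^2$. Enlarge $B$ to $\{\sfd_A\ge r\}$, and then enlarge $A$ to $\{\sfd_B\ge r\}$. The new pair is still a minimizer and satisfies (1).

Let $x$ maximize $\sfd_B$ and let $y$ maximize $\sfd_A$. By (1), $x\in A$ and $y\in B$. A geodesic from $x$ to $y$ thus contains a point $z$ with $\sfd_A(z)=r$, and $z\in B$. Hence $\sfd_B(x)\le\sfd(x,z)$ and $\sfd_A(y)\le r+\sfd(z,y)$. Adding these gives (2).

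\medskip
\textbf{Step 2.} Let $Z$ be a lower set for $u=\sfd_A$. To prove $h_Z(r)\le\lambda h_Z(0)$ we may assume, by \eqref{E:trim}, that $Z=Z^{(r)}\ne\emptyset$. Then $h_Z(0)<\infty$. Let $T=Z\cap\{u=r\}\subset B$, and let $Y_\eta$ be as in \eqref{E:Y} with $t=r$. For $\ve\in(0,r)$ the pair
$$
A':=A\cap\{\sfd_T\ge r+\ve\},\qquad B':=B\cup\{\sfd_T\le\ve\}
$$
is admissible. We estimate what $B$ gains and what $A$ loses.

By \eqref{E:Y0}, $B'\setminus B$ contains $Z\cap\{r-\ve<u<r\}$. So Lemma \ref{L:mono}(1) gives
\begin{equation}\label{E:gain}
\liminf_{\ve\downarrow0}\frac{\mm(B'\setminus B)}\ve\ge h_Z(r).
\end{equation}
Next, $A\setminus A'\subset Y_\ve\cap\{r\le\sfd_T<r+\ve\}$. Lemma \ref{L:mono}(1), applied to $\sfd_T$ and $Y_\ve$, gives for every $s\in(0,r)$
$$
\frac{\mm(A\setminus A')}\ve\le\frac{w(r+\ve)}{w(r-s)}\cdot\frac{\mm(Y_\ve\cap\{r-s<\sfd_T<r\})}s .
$$
As $\ve\downarrow0$, the set on the right decreases to $Z\cap\{0<u<s\}$, by \eqref{E:Y0}. Letting first $\ve\downarrow0$ and then $s\downarrow0$, we get
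\begin{equation}\label{E:loss}
\limsup_{\ve\downarrow0}\frac{\mm(A\setminus A')}\ve\le h_Z(0).
\end{equation}
In particular $\mm(A\setminus A')\to0$. Also $\mm(B'\setminus B)\to0$, since $T\subset B$ is compact.

\medskip
\textbf{Step 3.} If an admissible pair has measures $\mm(A)+\xi$ and $\mm(B)+\zeta$, then minimality of $(A,B)$ reads
\begin{equation}\label{E:EL}
(\lambda-\Lambda r\xi)\,\xi+\zeta\le0 .
\end{equation}
For the pair of Step 2 this says $\mm(B'\setminus B)\le(\lambda+o(1))\,\mm(A\setminus A')$. By \eqref{E:gain} and \eqref{E:loss}, $h_Z(r)\le\lambda h_Z(0)$.

Step 2 used only (1), so it applies with $A$ and $B$ exchanged. Then \eqref{E:EL} says $(\lambda+o(1))\,\mm(A'\setminus A)\le\mm(B\setminus B')$. Hence $\lambda h_Z(r)\le h_Z(0)$ for every lower set $Z$ for $\sfd_B$.
\end{proof}

\section{Sharp and rigid isoperimetric inequalities}\label{S:iso}

\subsection{Sharp lower bounds for the isoperimetric profile}

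Theorems \ref{T:HK} and \ref{T:pair} together give the two-sided estimate on which the smooth proofs rest.

\begin{theorem}\label{T:two}
Let $X$ be a compact $\CD^*(K,N)$ space with $N>1$. Let $E\subset X$ be Borel, with $v:=\mm(E)\in(0,1)$ and $\mm^+(E)<p<\infty$. Then there are $H\in\R$ and $a,b>0$ with $a+b\le\diam X$ such that
\begin{equation}\label{E:two}
v\le p\int_{-a}^0J_H,\qquad1-v\le p\int_0^bJ_H .
\end{equation}
\end{theorem}

\begin{proof}
Put $p_0:=\mm^+(E)$ and choose $r_n\downarrow0$ with $(\mm(E^{r_n})-v)/r_n\to p_0$. Then $\mm(\overline E)=\lim_n\mm(E^{r_n})=v$. At scale $r_n$ the pair $(\overline E,X\setminus E^{r_n})$ is admissible, and its value of $F$ tends to $p_0$.

Fix $\Lambda>p_0/\min\{v,1-v\}^2$. For large $n$, Theorem \ref{T:pair} gives minimizers $(A_n,B_n)$ with $F(A_n,B_n)\le p_0+o(1)$. Pass to a subsequence along which
$$
\mm(A_n)\to v',\qquad\max\sfd_{B_n}\to a,\qquad\max\sfd_{A_n}\to b .
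$$
Then $a+b\le\diam X$ and $|v'-v|\le\sqrt{p_0/\Lambda}$, so $v'\in(0,1)$. The collar
$$
X\setminus(A_n\cup B_n)=\{0<\sfd_{A_n}<r_n\}=\{0<\sfd_{B_n}<r_n\}
$$
has measure at most $(p_0+o(1))r_n$. In particular $\mm(B_n)\to1-v'$.

Put $H:=2\Lambda(v-v')$. At scale $r_n$, the set $A_n$ has growth at most $1+Hr_n+o(r_n)$, and $B_n$ has growth at most $1-Hr_n+o(r_n)$. Theorem \ref{T:HK}, applied to $B_n$ and to $A_n$, gives
$$
v'\le p_0\int_0^aJ_{-H}=p_0\int_{-a}^0J_H,\qquad1-v'\le p_0\int_0^bJ_H .
$$
In particular $a,b,p_0>0$. If $\Lambda$ was chosen large enough, then $v/v'$ and $(1-v)/(1-v')$ are at most $p/p_0$, and \eqref{E:two} follows.
\end{proof}

When $K\ge0$, the function $J_H^{1/(N-1)}$ is concave on its support, so it lies below its tangent at $0$ there. Thus, for $H\neq0$, on one side of the origin $J_H$ is at most $1$ and vanishes beyond distance $(N-1)/|H|$. For any $H$ satisfying \eqref{E:two} we therefore have
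\begin{equation}\label{E:Hbound}
\frac{|H|}{N-1}\le\gamma:=\frac p{\min\{v,1-v\}},\qquad J_H(t)\le(1+\gamma|t|)^{N-1}\qquad(K\ge0).
\end{equation}

\begin{proof}[Proof of Theorems \ref{T:LG} and \ref{T:main}]
We may assume that $v:=\mm(E)\in(0,1)$, that $\mm^+(E)<\infty$, and that $D<\infty$ or $K>0$. Fix a finite $p>\mm^+(E)$.

\medskip
\textbf{Step 1.} Let $N>1$ and take $H,a,b$ from Theorem \ref{T:two}. Enlarge $a,b$ so that $a+b=D$ if $D<\infty$, and $a=b=\infty$ otherwise. This preserves \eqref{E:two}. The functions
$$
V_-(G):=\frac1v\int_{-a}^0J_G,\qquad V_+(G):=\frac1{1-v}\int_0^bJ_G,\qquad G\in\R,
$$
are positive and continuous. The first is strictly decreasing and tends to $0$ at $+\infty$. The second is strictly increasing and tends to $0$ at $-\infty$. Hence they take a common value $V_*$ at a unique point $H_*$. By monotonicity and \eqref{E:two},
$$
V_*\ge\min\{V_-(H),V_+(H)\}\ge1/p .
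$$
Now $\int_{-a}^bJ_{H_*}=V_*$. So, for the model measure with density $J_{H_*}/V_*$ on $(-a,b)$, the half-line $(-\infty,0]$ has measure $v$ and Minkowski content $1/V_*$. By \eqref{E:model},
\begin{equation}\label{E:end}
\cI_{K,N,D}(v)\le1/V_*\le p .
\end{equation}
Letting $p\downarrow\mm^+(E)$ proves Theorem \ref{T:main} for $N>1$.

If $K>0$ and $D=\infty$, the model density is a translate of a multiple of one arch of $\sin^{N-1}(t\sqrt{K/(N-1)})$. For integer $N$ this means $1/V_*=|\partial C|/|\mathbb S|$, which proves Theorem \ref{T:LG}.

\medskip
\textbf{Step 2.} Let $N=1$ and $K\ge0$. By definition $X$ satisfies $\CD^*(K,N')$ for every $N'>1$. Apply Theorem \ref{T:two} with $N'$, add the two inequalities \eqref{E:two}, and use \eqref{E:Hbound}:
$$
1\le p\,L\,(1+\gamma L)^{N'-1},\qquad L:=\min\big\{D,\ \pi\sqrt{(N'-1)/K}\big\}.
$$
Here the second entry of the minimum is the length of the support of $J_{H,K,N'}$, and is read as $+\infty$ if $K=0$. Let $N'\downarrow1$. If $K=0$ we obtain $p\ge1/D$, as required. If $K>0$ we obtain a contradiction, so in this degenerate case no set of measure in $(0,1)$ has finite Minkowski content.
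\end{proof}

\subsection{Rigidity and almost rigidity}

\begin{proof}[Proof of Corollary \ref{C:rigid}]
Put $p:=\cI_{N-1,N,\infty}(v)$. Suppose that the first assertion fails for a sequence $\delta_n\downarrow0$. Apply Theorem \ref{T:two} to the corresponding spaces, with $p+2\delta_n$ in place of $p$. By \eqref{E:Hbound} the resulting numbers $H_n$ are bounded. Passing to a limit, we find $H,a,b$ with $a+b\le\pi-\ve$ which satisfy \eqref{E:two} for $J_H=J_{H,N-1,N}$.

Let $V_\pm,H_*,V_*$ be as in Step 1 above, for $K=N-1$ and $D=\infty$. The first inequality of \eqref{E:end} says $V_*\le1/p$. Hence
$$
V_*\le\frac1v\int_{-a}^0J_H\le V_-(H),\qquad V_*\le\frac1{1-v}\int_0^bJ_H\le V_+(H).
$$
Strict monotonicity of $V_\pm$ forces $H=H_*$ and equality throughout. Then $[-a,b]$ contains the support of $J_H$, which has length $\pi$. This is a contradiction.

If $\cI_{(X,\sfd,\mm)}(v)=\cI_{N-1,N,\infty}(v)$, the first assertion applies for every $\ve>0$, so $X$ contains two points at distance $\pi$. By Ketterer's maximal diameter theorem \cite[Theorem 1.4]{Ket}, an $\RCD^*(N-1,N)$ space with $N\ge2$ and with two such points is isomorphic to the spherical suspension $[0,\pi]\times^{N-1}_{\sin}Y$ of an $\RCD^*(N-2,N-1)$ space $Y$.
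\end{proof}

\end{document}
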